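\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{example}{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\htop}{h_{\rm top}}
\numberwithin{equation}{section}

\title{Typical growth of periodic points along monotone centres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count periodic points of partially hyperbolic diffeomorphisms whose centre splits into line bundles with invariant orientations. Baire generic maps of this kind can have arbitrarily fast growth. We prove that in every family which moves points monotonically along the centre, the growth rate is at most the topological entropy for almost every parameter. Such families pass through every map of the class, so this answers Arnold's question on exponential growth ``with probability one'' for this class. For accessible maps with circle centre leaves over an Anosov diffeomorphism, the strong stable fibres give more: for almost every parameter, either there is no periodic point, or the number of points of period $n$ is comparable to $e^{n\htop}$ along an arithmetic progression.
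\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a diffeomorphism of a closed manifold $M$. We study the numbers
\[
P_n(f):=\#\Fix(f^n),\qquad \Fix(f^n)=\{x\in M: f^n(x)=x\}.
\]
If $f$ satisfies Axiom~A, then
\begin{equation}\label{eq:bowen}
\limsup_{n\to\infty}\frac1n\log P_n(f)=\htop(f),
\end{equation}
and Bowen \cite{Bo78} asked whether this identity is generic. Artin and Mazur \cite{AM} had shown that a dense set of maps has at most exponentially many isolated periodic points. But Kaloshin \cite{Ka} found open sets in which Baire generic maps beat any prescribed growth rate.

What remains is the measure theoretic question, posed by Arnold \cite{Ar}: \emph{does $P_n(f)$ grow at most exponentially with probability one?} Following Hunt and Kaloshin, we understand this in the sense of prevalence \cite{HSY}. Their result \cite{HK,KH} is that a prevalent $C^{1+\rho}$ diffeomorphism satisfies
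\begin{equation}\label{eq:KH}
P_n(f)\leqslant\exp(Cn^{1+\delta})\qquad\text{for every $\delta>0$ and some }C=C(f,\delta),
\end{equation}
and that the hyperbolicity of its periodic points decays at most at the same speed. To our knowledge, \eqref{eq:KH} has remained the best bound even for partially hyperbolic maps with one-dimensional centre.

\subsection{The contribution of this paper}
We answer Arnold's question for the $C^1$-open class of partially hyperbolic diffeomorphisms whose centre is a dominated sum of line bundles with invariant orientations. Theorem~\ref{theo:rate} replaces \eqref{eq:KH} by $e^{(\htop+o(1))n}$, in every class of smoothness, with a corresponding bound on the hyperbolicity. One parameter is enough. The identity \eqref{eq:bowen} and equidistribution follow whenever there is a hyperbolic measure of maximal entropy. For accessible maps with circle centre leaves, Theorem~\ref{theo:circle} removes the $o(1)$.

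For diffeomorphisms without such a splitting, or without invariant orientations, we leave the question open.

\subsection{Relations to chaotically driven sigmoidal maps}
Our setting is related to the work of Keller and Otani \cite{KO} on skew products with increasing fibre maps over a baker map. They observe that the fibre exponent is constant along strong stable fibres, and deduce that a non-attracting invariant graph over a Gibbs measure consists of such fibres. If this graph is pinched between the bounding graphs, which are made of unstable fibres, the system is degenerate \cite[Lemmas 3.3, 3.4 and Theorem 3]{KO}. The number of invariant graphs is at most three in their model, because the fibre maps have negative Schwarzian derivative.

A periodic orbit is an invariant graph over a periodic itinerary, and our argument has some parallels with theirs. The strong directions reduce the problem to increasing maps in one dimension. In place of a Schwarzian hypothesis, we bound the number of graphs over an itinerary on average over the parameter (Lemma~\ref{lem:cell}). Sliding along strong stable fibres then shows that itineraries with a neutral graph are exponentially rare, unless the system is degenerate (Lemmas~\ref{lem:moment} and~\ref{lem:neutral}). In our generality, the saturation of non-attracting measures by strong stable fibres is the invariance principle of Ledrappier \cite{Le} and Avila and Viana \cite{AV}.

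\subsection{Relations to fast growth}
A one-dimensional centre does not prevent fast growth. It is locally $C^1$-generic by \cite{BDF}. Asaoka, Shinohara and Turaev \cite{AST1,AST2} proved that it is locally $C^r$-generic under sign conditions on second and Schwarzian derivatives along the centre. Berger \cite{Be} constructed open sets of finitely smooth families in which, generically, \emph{every} parameter has fast growth. So Arnold's question cannot be answered for arbitrary generic families. Theorem~\ref{theo:rate} gives an open set of families, meeting every map of our class, in which fast growth has measure zero.

\subsection{Relations to closing lemmas and entropy}
Pushing along the centre is the perturbation that Gan and Shi \cite{GS} used to \emph{create} periodic points. We use it to limit their number, by integrating over the parameter as in the formulas of Banach and of Kac and Rice. For smooth surface diffeomorphisms, Burguet \cite{Bu} counted the periodic points whose exponents are bounded away from zero. The difficulty here lies in the other periodic points.

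Measures of maximal entropy for circle centre leaves were classified in \cite{RRTU}; see also \cite{TY,UVY}. Lemma~\ref{lem:moment} is a variant of these results, combined with a standard argument for mostly contracting systems \cite{Do}.

\section{Monotone families of partially hyperbolic maps: Model and results}

\subsection{Preliminaries}

\begin{hypothesis}\label{hyp:split}
The $C^1$ diffeomorphism $f$ has a dominated splitting
\[
TM=E^s\oplus E^1\oplus\dots\oplus E^k\oplus E^u .
\]
The bundle $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. Each $E^i$, $1\leqslant i\leqslant k$, is one-dimensional and has an orientation preserved by $Df$.
\end{hypothesis}

This condition is $C^1$-open, and the splitting depends continuously on $f$ \cite[Appendix B]{BDV}. No integrability of the centre is assumed.

\begin{hypothesis}\label{hyp:mono}
$I\subseteq\R$ is an open interval, and $(t,x)\mapsto f_t(x)$ is $C^1$ on $I\times M$. Each $f_t$ satisfies Hypothesis~\ref{hyp:split}, with a splitting that is continuous in $t$. For all $t,x,i$, the vector $\partial_tf_t(x)$ has a positive component along $E^i_t(f_t(x))$.
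\end{hypothesis}

We call such a family \emph{monotone}.

\begin{example}\label{ex:main}
a) Let $f$ satisfy Hypothesis~\ref{hyp:split}, and let $e^i$ be the positive unit vector field of $E^i$. Choose a smooth vector field uniformly close to $e^1+\dots+e^k$, with flow $X^t$. There are $t_0>0$ and a $C^1$-neighbourhood of $f$ such that
\begin{equation}\label{eq:probe}
(X^t\circ g)_{|t|<t_0}
\end{equation}
is monotone for every $g$ in this neighbourhood. This applies, for instance, near the time-one map of any Anosov flow.

b) Let $T$ be an Anosov diffeomorphism, and let $g_\theta$ be increasing circle diffeomorphisms depending smoothly on $\theta$. If $(\theta,y)\mapsto(T\theta,g_\theta(y))$ is partially hyperbolic with the circles as centre leaves, then $f_t(\theta,y)=(T\theta,g_\theta(y)+t)$ is monotone.
\end{example}

For $p\in\Fix(f^n)$, let $\Lambda_n^i(p)>0$ be the eigenvalue of $Df^n(p)$ on $E^i(p)$. We measure the hyperbolicity of $p$ by
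\[
\gamma_n(p):=\min\{1,|\log\Lambda^1_n(p)|,\dots,|\log\Lambda_n^k(p)|\},
\]
and put $1/0=\infty$. For continuous $\psi:M\to\R$, write $S_n\psi=\sum_{j<n}\psi\circ f^j$ and let $\mathcal P(f,\psi)$ be the topological pressure. In a family, these objects refer to the map $f_t$ under consideration.

\subsection{The growth rate}

\begin{theorem}[Growth and hyperbolicity]\label{theo:rate}
Let $(f_t)$ be monotone. For Lebesgue-a.e.\ $t$, all periodic points of $f_t$ are hyperbolic, and for every continuous $\psi$,
\begin{equation}\label{eq:main}
\limsup_{n\to\infty}\frac1n\log\sum_{p\in\Fix(f_t^n)}\frac{e^{S_n\psi(p)}}{\gamma_n(p)}\leqslant\mathcal P(f_t,\psi).
\end{equation}
In particular, for every $\varepsilon>0$ and all large $n$,
\[
P_n(f_t)\leqslant e^{(\htop(f_t)+\varepsilon)n}
\quad\text{and}\quad
\gamma_n(p)\geqslant e^{-(\htop(f_t)+\varepsilon)n}\ \text{ for all }p\in\Fix(f_t^n).
\]
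\end{theorem}

Apply this to \eqref{eq:probe}. Near any map satisfying Hypothesis~\ref{hyp:split}, the exceptional maps meet each curve $t\mapsto X^t\circ g$ in a null set. Thus the conclusion is locally prevalent in $C^r$ for every $1\leqslant r\leqslant\infty$, with a one-dimensional probe.

\begin{corollary}\label{cor:bowen}
Let $t$ be as in Theorem~\ref{theo:rate}. Suppose that $f_t$ is $C^2$, has positive entropy, and has a hyperbolic ergodic measure of maximal entropy. Then \eqref{eq:bowen} holds for $f_t$. Moreover, there is $q\geqslant1$ such that every limit of the uniform distributions on $\Fix(f_t^{qn})$, $n\to\infty$, is a measure of maximal entropy.
\end{corollary}

\subsection{Circle centre leaves}

A partially hyperbolic map is \emph{accessible} if any two points are joined by a path consisting of finitely many arcs in strong stable and strong unstable leaves.

\begin{hypothesis}\label{hyp:circle}
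The family is monotone and $C^2$ in $(t,x)$, and $k=1$. Each $f_t$ is dynamically coherent and accessible. There is a transitive Anosov diffeomorphism $T$ of a closed connected manifold $N$ with the following property. For each $t$, the centre leaves are the fibres of a continuous circle bundle $\pi_t:M\to N$ with $\pi_t\circ f_t=T\circ\pi_t$, and $\pi_t$ maps strong stable and unstable leaves homeomorphically onto stable and unstable leaves of $T$.
\end{hypothesis}

Homeomorphisms between circles create no entropy, so $\htop(f_t)=\htop(T)=:h$ for all $t$.

\begin{theorem}[Purely exponential growth]\label{theo:circle}
Assume Hypothesis~\ref{hyp:circle}. For Lebesgue-a.e.\ $t$, either $f_t$ has no periodic point, or there are $C,\chi,\varepsilon>0$ and $q\geqslant1$ such that:
\begin{enumerate}
\item[a)] $P_n(f_t)\leqslant Ce^{nh}$ for all $n$, and $P_n(f_t)\geqslant C^{-1}e^{nh}$ for all large multiples $n$ of $q$.
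\item[b)] For large $n$, at most $e^{(h-\varepsilon)n}$ points $p\in\Fix(f_t^n)$ satisfy $|\log\Lambda_n^1(p)|<\chi n$.
\item[c)] The conclusions of Corollary~\ref{cor:bowen} hold.
\end{enumerate}
\end{theorem}

\noindent\textbf{Example~\ref{ex:main}} (continued).
For transitive $T$, the fibred structure in b) persists under $C^1$-small perturbations \cite{HPS}. Accessibility is $C^1$-open and $C^r$-dense \cite{Di,BHHTU}. So is the existence of a hyperbolic periodic point, as one sees by perturbing along a periodic centre circle. Hence a)--c) are locally prevalent in an open and dense set of these maps, for $r\geqslant2$.

\begin{remark}(Degenerate cases)
The maps $(\theta,y)\mapsto(T\theta,y+g(\theta)+t)$ have circles of periodic points for countably many $t$, and no periodic point for all other $t$. So the null set, the inequality in \eqref{eq:main} and the first alternative in Theorem~\ref{theo:circle} are all needed. The maps $(\theta,y)\mapsto(T\theta,t-y)$ have circles of periodic points for every $t$. So Theorem~\ref{theo:rate} fails without the invariant orientation.
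\end{remark}

\section{Proofs of the main results}

Both theorems are local in $t$. We therefore work on a small compact interval $I_0\subset I$, with a smooth adapted metric \cite{Go}. Put $\varphi_t^i(x)=\log\|Df_t|E^i_t(x)\|$. There is $\kappa>0$ such that, for $t\in I_0$,
\[
\|Df_t|E_t^s\|\leqslant e^{-\kappa},\qquad
\|Df_t^{-1}|E_t^u\|\leqslant e^{-\kappa},\qquad
\varphi_t^{i+1}\geqslant\varphi_t^i+\kappa .
\]
If $k=1$, we write $\varphi$ for $\varphi_t^1$. The letter $C$ denotes constants that do not depend on $n$.

Monotonicity enters through the following observation.

\begin{lemma}\label{lem:scalar}
Let $(a_j),(b_j),(u_j)$ be $n$-periodic real sequences, with $K^{-1}\leqslant a_j,b_j\leqslant K$ and $u_{j+1}=a_ju_j+sb_j$ for some $s\in\R$. Put $\Lambda=a_0\cdots a_{n-1}$. For all $j$ and $0\leqslant m<n$,
\begin{equation}\label{eq:scalar}
|s|\leqslant\frac{K\,|1-\Lambda|}{a_{j-1}\cdots a_{j-m}}\,|u_j|
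\qquad\text{and}\qquad
|s|\leqslant K^2\min\{1,|\log\Lambda|\}\,|u_j| .
\end{equation}
\end{lemma}

\begin{proof}
Iterating over one period gives
\[
(1-\Lambda)u_j=s\sum_{m=0}^{n-1}a_{j-1}\cdots a_{j-m}\,b_{j-m-1}.
\]
All terms of the sum are positive, which proves the first estimate. Take $m=0$ if $\Lambda\leqslant1$, and $m=n-1$ otherwise. This gives $|s|\leqslant K^2(1-e^{-|\log\Lambda|})|u_j|$, and hence the second estimate.
\end{proof}

Let $\Gamma_n=\{(t,x)\in I_0\times M:f_t^n(x)=x\}$. For $(t,x)\in\Gamma_n$, write $x_j=f_t^j(x)$. An \emph{$(n,\delta)$-cell} is a compact set $Z\subseteq\Gamma_n$ such that
\[
|t-t'|\leqslant\delta\quad\text{and}\quad d(x_j,x_j')\leqslant\delta\qquad\text{for all }(t,x),(t',x')\in Z,\ j\in\Z .
\]
Put $Z_t=\{x:(t,x)\in Z\}$. A cell plays the role of one fibre over one periodic itinerary.

\begin{lemma}\label{lem:cell}
For every $\eta\in(0,\kappa/8)$ there is $\delta>0$ such that, for all $n$ and every $(n,\delta)$-cell $Z$:
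\begin{enumerate}
\item[a)] $\displaystyle\int_{I_0}\sum_{p\in Z_t}\frac1{\gamma_n(p)}\,dt\leqslant C$.
\item[b)] Let $k=1$. Suppose that some $(t^*,x^*)\in Z$ satisfies $|S_n\varphi(x^*)|\leqslant A$ and $\sum_{l=j-m}^{j-1}\varphi(x_l^*)\geqslant B$, for some $j$ and some $0\leqslant m<n$. Then
\[
\int_{I_0}\#Z_t\,dt\leqslant Ce^{A-B+2\eta n}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a reference point $(t^*,x^*)\in Z$. In this proof, $C$ and $K$ do not depend on $\delta$ once $\delta$ is small, and $o(1)$ refers to $\delta\to0$, uniformly in $n$ and $Z$.

\emph{Step 1: the difference of two orbits.}
Let $(t,x),(t',x')\in Z$. Put $s=t'-t$ and $v_j=\exp_{x_j}^{-1}(x_j')$. Integrate the derivative of
\[
(\sigma,v)\mapsto\exp_{x_{j+1}}^{-1}f_{t+\sigma}(\exp_{x_j}v)
\]
along the segment from $(0,0)$ to $(s,v_j)$. We obtain
\[
v_{j+1}=M_jv_j+sY_j,\qquad M_j=Df_t(x_j)+o(1),\quad Y_j=\partial_tf_t(x_j)+o(1),
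\]
where all sequences are $n$-periodic.

By the cone criterion \cite[Appendix B]{BDV}, the sequence $(M_j)$ has an $n$-periodic invariant splitting $F_j^s\oplus F_j^1\oplus\dots\oplus F_j^k\oplus F^u_j$, which is $o(1)$-close to the splitting of $f_t$ at $x_j$. The components of $v_j$ in $F_j^s$ and $F_j^u$ are given by geometric series, so they have norm at most $C|s|$.

Let $u_j^i$ be the coordinate of $v_j$ along the positive unit vector of $F_j^i$. By Hypotheses~\ref{hyp:split} and~\ref{hyp:mono}, for small $\delta$,
\begin{equation}\label{eq:rec}
u^i_{j+1}=a_j^iu_j^i+sb_j^i,\qquad K^{-1}\leqslant a_j^i,b_j^i\leqslant K,\qquad
|\log a_j^i-\varphi^i_{t^*}(x_j^*)|\leqslant\eta .
\end{equation}
Put $\chi^i=\frac1n\sum_{l<n}\varphi^i_{t^*}(x_l^*)$.

Suppose first that $|\chi^i|\geqslant\kappa/4$ for all $i$. Then no product $a_0^i\cdots a_{n-1}^i$ equals $1$, so $s=0$ forces $v_j=0$. Hence $\#Z_t\leqslant1$. Also $\gamma_n\geqslant\min\{1,\kappa/8\}$ on $Z$, and a) follows.

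\emph{Step 2: one direction controls the others.}
Now suppose that $|\chi^i|<\kappa/4$ for some $i$. Choose $j$ at which the periodic function
\[
j\mapsto\sum_{0\leqslant l<j}\big(\varphi^i_{t^*}(x_l^*)-\chi^i\big)
\]
is minimal. For every $m\geqslant0$,
\[
\sum_{l=j-m}^{j-1}\varphi_{t^*}^i(x_l^*)\leqslant\frac{m\kappa}4,
\qquad
\sum_{l=j}^{j+m-1}\varphi_{t^*}^i(x_l^*)\geqslant-\frac{m\kappa}4 .
\]
By domination, $a^{i'}_{j-1}\cdots a^{i'}_{j-m}\leqslant e^{-m\kappa/2}$ for $i'<i$, and $a^{i'}_j\cdots a^{i'}_{j+m-1}\geqslant e^{m\kappa/2}$ for $i'>i$. Solving \eqref{eq:rec} from the past in the first case, and from the future in the second, gives $|u_j^{i'}|\leqslant C|s|$ for $i'\ne i$.

Put $\Lambda=a_0^i\cdots a^i_{n-1}$. Lemma~\ref{lem:scalar} now yields
\begin{equation}\label{eq:cone}
|s|\leqslant C\min\{1,|\log\Lambda|\}\,|u_j^i|,\qquad |v_j|\leqslant C|u_j^i| .
\end{equation}

\emph{Step 3: the cell is a Lipschitz graph.}
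Let $\ell(y)$ be the $E^i$-coordinate of $\exp_{x_j^*}^{-1}(y)$ in the splitting of $f_{t^*}$. Then
\[
\ell(x_j')-\ell(x_j)=u_j^i+o(1)|v_j| .
\]
By \eqref{eq:cone}, for small $\delta$,
\begin{equation}\label{eq:ell}
|\ell(x_j')-\ell(x_j)|\geqslant\tfrac12|u_j^i|\geqslant C^{-1}\big(|t-t'|+d(x_j,x_j')\big).
\end{equation}
Thus $(t,x)\mapsto\ell(x_j)$ maps $Z$ homeomorphically onto a compact set $D\subseteq[-C,C]$. The parameter is a Lipschitz function $t=\tau(z)$ of $z\in D$. Extend $\tau$ to a Lipschitz function on $\R$, and regard $\gamma_n$ as a function on $D$.

Keep $n$ fixed and let $(t',x')\to(t,x)$ in $Z$. Then $M_l\to Df_t(x_l)$ for every $l$, so $\Lambda\to\Lambda_n^i(x)$. For $i'\neq i$ we have $|\log\Lambda_n^{i'}(x)|\geqslant\kappa/2$. So \eqref{eq:cone} and \eqref{eq:ell} imply that $|\tau'|\leqslant C\gamma_n$ almost everywhere on $D$.

We apply the area formula \cite[3.2.5]{Fe}. It shows that $\tau(\{\gamma_n=0\})$ is a null set, and that
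\[
\int_{I_0}\sum_{p\in Z_t}\frac1{\gamma_n(p)}\,dt=\int_{D\cap\{\gamma_n>0\}}\frac{|\tau'|}{\gamma_n}\,dz\leqslant C .
\]
This proves a).

If $k=1$, there is no index $i'\ne i$. Then \eqref{eq:cone} and \eqref{eq:ell} hold for every $j$, whatever the value of $\chi^1$. Take $(t^*,x^*)$, $j$ and $m$ as in b). By \eqref{eq:rec}, we have $|1-\Lambda|\leqslant e^{A+\eta n}$ and $a^1_{j-1}\cdots a^1_{j-m}\geqslant e^{B-\eta n}$. The first estimate in \eqref{eq:scalar} bounds the Lipschitz constant of $\tau$ on $D$ by $Ce^{A-B+2\eta n}$. The area formula gives b).
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\delta>0$, $t_1\in I_0$ and $a>\mathcal P(f_{t_1},\psi)$. There is a neighbourhood $J$ of $t_1$ in $I_0$ such that, for every $n$, the set $\Gamma_n\cap(J\times M)$ is covered by finitely many $(n,\delta)$-cells $Z$ with
\[
\sum_Z\sup_Ze^{S_n\psi}\leqslant Ce^{an}.
\]
\end{lemma}

\begin{proof}
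Take a finite open cover of $M$ by sets of diameter at most $\delta$, on each of which $\psi$ oscillates by less than $\frac12(a-\mathcal P(f_{t_1},\psi))$. By the description of pressure through open covers \cite[Section 9.1]{Wa}, there are $m$ and a set $\mathcal W$ of words $(U_0,\dots,U_{m-1})$ in this cover such that the sets $\bigcap_lf_{t_1}^{-l}U_l$ cover $M$ and
\[
\sum_{\mathcal W}\exp\Big(\sum_{l<m}\sup_{U_l}\psi\Big)\leqslant e^{am}.
\]
By compactness, the same words cover $M$ for $f_t$, for all $t$ in a neighbourhood $J$ of length at most $\delta$. Every orbit of such an $f_t$ therefore follows a concatenation of words from $\mathcal W$.

For each concatenation of $\lceil n/m\rceil$ words, take the closure of the set of all $(t,x)\in\Gamma_n\cap(J\times M)$ that follow it. These cells have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:rate}]
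Fix $\psi$ and a rational number $a$. Let $\delta$ be given by Lemma~\ref{lem:cell} for $\eta=\kappa/10$, and let $W_n(t)$ be the sum in \eqref{eq:main}.

By Lemmas~\ref{lem:cell} and~\ref{lem:cover}, every $t_1$ with $\mathcal P(f_{t_1},\psi)<a$ has a neighbourhood $J$ with $\int_JW_n\,dt\leqslant Ce^{an}$ for all $n$. Hence
\[
\sum_nn^{-2}e^{-an}W_n(t)<\infty\qquad\text{for a.e. }t\in J .
\]
Countably many such neighbourhoods cover $\{t:\mathcal P(f_t,\psi)<a\}$. So, for a.e.\ $t$, every $W_n(t)$ is finite, and the left side of \eqref{eq:main} is at most every rational $a>\mathcal P(f_t,\psi)$.

Finiteness of the $W_n(t)$ shows that all periodic points are hyperbolic. Both sides of \eqref{eq:main} change by at most $\|\psi-\psi'\|_\infty$ when $\psi$ is replaced by $\psi'$, so a countable dense set of functions suffices. The last assertion is the case $\psi=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bowen}]
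Write $f=f_t$. By Ben Ovadia's theorem \cite{BO}, a $C^2$ diffeomorphism with positive entropy and a hyperbolic measure of maximal entropy satisfies
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty,\ q\mid n}e^{-n\htop(f)}P_n(f)>0\qquad\text{for some }q\geqslant1 .
\end{equation}
Together with Theorem~\ref{theo:rate}, this gives \eqref{eq:bowen}.

Let $\mu$ be a limit as in the statement. Jensen's inequality, \eqref{eq:main} and \eqref{eq:lower} give
\[
\htop(f)+\int\psi\,d\mu\leqslant\mathcal P(f,\psi)\qquad\text{for all }\psi .
\]
Under Hypothesis~\ref{hyp:split}, metric entropy is upper semi-continuous \cite{DFPV}. Hence $h_\mu(f)=\inf_\psi\big(\mathcal P(f,\psi)-\int\psi\,d\mu\big)\geqslant\htop(f)$ by \cite[Theorem 9.12]{Wa}.
\end{proof}

For Theorem~\ref{theo:circle} we need some preparation. Assume Hypothesis~\ref{hyp:circle}, and fix for the moment $f=f_t$ and $\pi=\pi_t$. Constants may now depend on $t$.

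If $x,x'\in N$ lie on one stable leaf, sliding along strong stable leaves defines a homeomorphism $h^s_{x,x'}:\pi^{-1}(x)\to\pi^{-1}(x')$. The unstable holonomies $h^u_{x,x'}$ are defined in the same way. The function $\varphi$ and the local holonomies are uniformly H\"older, with some exponent $\vartheta\in(0,1]$ \cite{PSW}. Let $\nu$ be the measure of maximal entropy of $T$. It has full support and local product structure.

\begin{proposition}[{\cite[Section 4]{AV}; see also \cite{TY}}]\label{prop:IP}
Let $m$ be an $f$-invariant probability measure with $\pi_*m=\nu$ and with non-negative centre exponent almost everywhere. Suppose that its conditional measures $m_x$ on the fibres are invariant under unstable holonomies, for $x$ in a set of full measure. Then the $m_x$ can be chosen continuous in $x\in N$ and invariant under $f$ and under all stable and unstable holonomies.
\end{proposition}

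Let $\iota:\Sigma\to N$ be the coding by a Markov partition of small diameter \cite{Bo75}. Here $\Sigma$ is a mixing subshift of finite type, and $\iota$ sends its Parry measure to $\nu$. We lift $f$ to
\[
\hat M=\{(\omega,z)\in\Sigma\times M:\pi(z)=\iota\omega\}.
\]
The \emph{plaque} through $(\omega,y)\in\hat M$ consists of the points $(\omega',h^u_{\iota\omega,\iota\omega'}(y))$ with $\omega'_l=\omega_l$ for all $l\leqslant0$. It carries the probability measure under which $\omega_1',\omega_2',\dots$ is the Parry chain started at $\omega_0$. We write $\E$ for the corresponding expectation. The following properties are immediate.
\begin{enumerate}
\item[(P1)] Prescribing $\omega'_1,\dots,\omega'_n$ defines a piece of the plaque of measure at least $C^{-1}e^{-nh}$. The $n$th iterate of this piece, with the normalized measure, is again a plaque.
\item[(P2)] Points $z,z'$ of one such piece satisfy $d(f^jz,f^jz')\leqslant Ce^{-\kappa(n-j)}$ for $0\leqslant j\leqslant n$. Hence $|S_n\varphi(z)-S_n\varphi(z')|\leqslant C_0$, for a constant $C_0$.
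\item[(P3)] The plaque measure depends continuously on $(\omega,y)$. So the averages of plaque measures form a compact set.
\end{enumerate}

\begin{lemma}\label{lem:moment}
Suppose that $f$ has a hyperbolic periodic point. Then $f$ has a hyperbolic ergodic measure of maximal entropy. Moreover, there are $\beta\in(0,1]$ and $\varepsilon_0>0$ such that $\E\,e^{\beta S_n\varphi}\leqslant Ce^{-\varepsilon_0n}$ for all plaques and all $n$.
\end{lemma}

\begin{proof}
Call an invariant probability measure on $\hat M$ a \emph{$u$-state} if it is an average of plaque measures. Its projection to $\Sigma$ is stationary and has the Parry transition probabilities, so it is the Parry measure.

The image of a $u$-state on $M$ has conditional measures that are invariant under unstable holonomies. Within a local unstable set of $\Sigma$ this holds by definition. It extends to whole leaves, because two typical points of one unstable leaf have backward iterates in one local unstable set.

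We claim that the centre exponent of a $u$-state is negative almost everywhere. Let $G$ be the set on which the backward Birkhoff averages of $\varphi$ converge to a non-negative limit. It is an invariant union of plaques. If it has positive measure, conditioning on $G$ gives a $u$-state whose image on $M$ satisfies the assumptions of Proposition~\ref{prop:IP}.

Let $(m_x)$ be the resulting continuous family. The set $\{z:z\in\supp m_{\pi(z)}\}$ is non-empty and is saturated by strong stable and unstable leaves. By accessibility it equals $M$. Thus the return map of each periodic centre circle preserves a measure of full support. But on the circle through a hyperbolic periodic point, this map has wandering points. The claim follows.

By (P1) and (P3), every limit of Ces\`aro averages of iterated plaque measures is a $u$-state, even if the plaque varies. In particular, $u$-states exist. Almost every ergodic component of the image of a $u$-state projects to $\nu$, so it has entropy $h$, and it is hyperbolic by the claim.

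The same compactness argument shows that
\[
\limsup_{n\to\infty}\frac1n\sup_{\text{plaques}}\E\,S_n\varphi<0 .
\]
Fix $n_0$ such that $\E\,S_{n_0}\varphi\leqslant-C_0-1$ for all plaques. On each piece of length $n_0$, let $\Phi$ be the supremum of $S_{n_0}\varphi$. Then $\Phi$ is uniformly bounded, and $\E\Phi\leqslant-1$ by (P2). For small $\beta$ we get $\E e^{\beta\Phi}\leqslant1-\beta/2$, uniformly in the plaque. By (P1) and induction, $\E\,e^{\beta S_{ln_0}\varphi}\leqslant(1-\beta/2)^l$ for all $l$.
\end{proof}

The \emph{$n$-diameter} of a set is the largest diameter of its images under $f^j$, $0\leqslant j\leqslant n$. We next count the nearly neutral orbit segments, that is, those starting in
\[
Q^t_n(\alpha)=\Big\{z\in M:\Big|\sum_{l=i}^{j-1}\varphi(f_t^lz)\Big|\leqslant\alpha n\ \text{ for all }0\leqslant i<j\leqslant n\Big\}.
\]

\begin{lemma}\label{lem:neutral}
Suppose that $f=f_t$ has a hyperbolic periodic point. There are $\alpha,\varepsilon>0$ such that, for every $\delta>0$ and all $n$, the set $Q_n^t(\alpha)$ is covered by at most $C_\delta e^{(h-\varepsilon)n}$ sets of $n$-diameter at most $\delta$.
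\end{lemma}

\begin{proof}
Define $\alpha$ by $3\alpha/\vartheta+3\alpha=\varepsilon_0/2$. We may assume that $n$ is large.

For each symbol $a$, fix $\omega^a\in\Sigma$ with $\omega^a_0=a$. In the circle over $\iota\omega^a$, choose a set $\mathcal N_a$ of at most $Ce^{3\alpha n/\vartheta}$ points whose image under every local unstable holonomy is $e^{-3\alpha n}$-dense.

Let $z\in Q_n^t(\alpha)$, let $\omega$ be a code of $\pi(z)$, and put $a=\omega_0$. Let $\omega'$ have the past of $\omega^a$ and the future of $\omega$. Slide $z$ along its strong stable fibre to $z'=h^s_{\iota\omega,\iota\omega'}(z)$. Then $d(f^jz,f^jz')\leqslant Ce^{-\kappa j}$, and so
\[
|S_j\varphi(z')-S_j\varphi(z)|\leqslant C\qquad\text{for all }j .
\]

Choose $y\in\mathcal N_a$ such that $z''=h^u_{\iota\omega^a,\iota\omega'}(y)$ is joined to $z'$ by a centre arc of length at most $e^{-3\alpha n}$. We claim that the first $n$ images of this arc have length at most $e^{-\alpha n}$. If this holds before time $j\leqslant n$, then $S_j\varphi$ varies on the arc by at most $Cne^{-\vartheta\alpha n}\leqslant1$. The $j$th image then has length at most $Ce^{\alpha n}e^{-3\alpha n}\leqslant e^{-\alpha n}$, which proves the claim. It also follows that $S_n\varphi(z'')\geqslant-2\alpha n$.

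Give $z$ the label $(a,y,\omega_1,\dots,\omega_n)$. By (P2), we have $S_n\varphi\geqslant-3\alpha n$ on the corresponding piece of the plaque through $(\omega^a,y)$. By (P1), Lemma~\ref{lem:moment} and Markov's inequality, a plaque has at most $Ce^{(h+3\alpha-\varepsilon_0)n}$ such pieces. So the number of labels is at most $Ce^{(h-\varepsilon_0/2)n}$.

Two points $z_1,z_2$ with the same label satisfy
\[
d(f^jz_1,f^jz_2)\leqslant Ce^{-\kappa j}+Ce^{-\kappa(n-j)}+2e^{-\alpha n}\qquad(0\leqslant j\leqslant n).
\]
This is at most $\delta$, except for a number of times $j$ that is bounded in terms of $\delta$. Subdividing at those times costs a constant factor. The lemma follows with $\varepsilon=\varepsilon_0/2$.
\end{proof}

The next two lemmas are routine and are proved in the appendix.

\begin{lemma}\label{lem:shadow}
Let $\alpha>0$. For all large $n$, all $t,t'\in I_0$ with $|t-t'|\leqslant e^{-3\alpha n}$, and all $x\in Q_n^{t'}(\alpha)$, there is $z\in Q_n^t(2\alpha)$ with $d(f_t^jz,f_{t'}^jx)\leqslant e^{-\alpha n}$ for $0\leqslant j\leqslant n$.
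\end{lemma}

\begin{lemma}\label{lem:pliss}
For each $t$ and $\chi>0$ there is $C$ such that, for all $n$, each centre circle contains at most $C$ points $p\in\Fix(f_t^n)$ with $|S_n\varphi(p)|\geqslant\chi n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{theo:circle}]
Fix an integer $L\geqslant1$ and put $\alpha=1/L$. Every $p\in\Fix(f_t^n)$ is of at least one of three types:
\begin{enumerate}
\item[(H)] $|S_n\varphi(p)|\geqslant\alpha n/4$;
\item[(E)] $|S_n\varphi(p)|<\alpha n/4$ and $p\notin Q_n^t(\alpha)$;
\item[(N)] $p\in Q_n^t(\alpha)$.
\end{enumerate}

\emph{Type} (H). Such a point lies over $\Fix(T^n)$, and $P_n(T)\leqslant Ce^{nh}$ \cite{Bo71}. By Lemma~\ref{lem:pliss}, for each $t$ there are at most $Ce^{nh}$ points of this type.

\emph{Type} (E). The sum of $\varphi$ over some part of the period exceeds $\alpha n$ in absolute value. If this sum is negative, pass to the complementary part of the cycle. In both cases we find fewer than $n$ consecutive times over which the sum is at least $3\alpha n/4$.

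Take $\eta\leqslant\alpha/8$ in Lemma~\ref{lem:cell}, with the corresponding $\delta$. By part b) of that lemma, a cell containing a point of type (E) satisfies
\[
\int\#Z_t\,dt\leqslant Ce^{-\alpha n/4}.
\]
By Lemma~\ref{lem:cover} with $\psi=0$ and the compactness of $I_0$, the set $\Gamma_n$ is covered by $Ce^{(h+\alpha/8)n}$ cells. By the Borel--Cantelli lemma, for a.e.\ $t$ and all large $n$ there are at most $e^{(h-\alpha/10)n}$ points of type (E).

\emph{Type} (N). Now let $\delta$ belong to $\eta=\kappa/10$ in Lemma~\ref{lem:cell}. Let $J_L$ be the set of all $t\in I_0$ such that, for every $n\geqslant L$, the set $Q_n^t(2\alpha)$ is covered by at most $e^{(h-6\alpha)n}$ sets of $n$-diameter at most $\delta/2$.

For large $n$, divide $I_0$ into at most $Ce^{3\alpha n}$ intervals of length at most $e^{-3\alpha n}$. In each interval that meets $J_L$, choose one $t\in J_L$. Let $t'$ lie in this interval, and let $p\in\Fix(f_{t'}^n)$ be of type (N). By Lemma~\ref{lem:shadow}, the orbit of $p$ is shadowed by the $f_t$-orbit of a point in one of the sets covering $Q_n^t(2\alpha)$.

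The pairs $(t',p)$ that belong to the same interval and the same covering set have orbits within $\delta/2+2e^{-\alpha n}\leqslant\delta$ of each other. So they lie in one $(n,\delta)$-cell. Altogether, $Ce^{(h-3\alpha)n}$ cells contain all points of type (N) for all parameters in $J_L$.

Apply Lemma~\ref{lem:cell}a), the bound $\gamma_n\leqslant1$, and the Borel--Cantelli lemma to these cells. For all $t\in J_L$ outside a null set, and all large $n$, there are at most $e^{(h-2\alpha)n}$ points of type (N).

\emph{Conclusion.} Discard the null sets obtained for all $L$, together with the null set of Theorem~\ref{theo:rate}. Let $t$ be a remaining parameter for which $f_t$ has a periodic point. This point is hyperbolic, so $t\in J_L$ for all large $L$ by Lemma~\ref{lem:neutral}. Fix such an $L$.

Since $S_n\varphi(p)=\log\Lambda_n^1(p)$, the estimates for (E) and (N) prove b) with $\chi=\alpha/4$. Each $P_n(f_t)$ is finite, so adding the estimate for (H) gives the upper bound in a). By Lemma~\ref{lem:moment}, $f_t$ has a hyperbolic ergodic measure of maximal entropy. Hence \eqref{eq:lower} gives the lower bound in a), and Corollary~\ref{cor:bowen} gives c).
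\end{proof}

\appendix
\section{Further proofs}

\begin{proof}[Proof of Lemma~\ref{lem:shadow}]
Put $x_j=f_{t'}^j(x)$. The points $\exp_{x_j}v_j$, $0\leqslant j\leqslant n$, form an orbit segment of $f_t$ if and only if
\[
v_{j+1}=Df_{t'}(x_j)v_j+R_j(v_j),
\qquad
R_j(v):=\exp_{x_{j+1}}^{-1}f_t(\exp_{x_j}v)-Df_{t'}(x_j)v .
\]
The maps $R_j$ are continuous, and $|R_j(v)|\leqslant C(|t-t'|+|v|^2)$.

Consider the linear problem $w_{j+1}=Df_{t'}(x_j)w_j+r_j$, where $w_0$ has zero stable and centre components and $w_n$ has zero unstable component. It has a unique solution. Since $x\in Q_n^{t'}(\alpha)$, this solution satisfies
\[
\max_j|w_j|\leqslant Cne^{\alpha n}\max_j|r_j| .
\]
With $r_j=R_j(v_j)$, the map $v\mapsto w$ sends the ball $\max_j|v_j|\leqslant e^{-3\alpha n/2}$ into the ball of radius $Cne^{-2\alpha n}$. For large $n$, Brouwer's theorem provides a fixed point. Put $z=\exp_{x_0}v_0$.

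The function $(t,x)\mapsto\varphi^1_t(x)$ is uniformly continuous. So corresponding sums along the two orbits differ by $o(n)$, and $z\in Q_n^t(2\alpha)$ for large $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pliss}]
Write $f=f_t$. Passing to $f^{-1}$ if necessary, it suffices to count the points with $S_n\varphi(p)\leqslant-\chi n$. Call $j\in\{0,\dots,n-1\}$ \emph{good} for $p$ if $S_m\varphi(f^jp)\leqslant-m\chi/2$ for all $m\geqslant1$.

By the maximal ergodic theorem on the periodic orbit, the sum of $\varphi+\chi/2$ over the times that are not good is non-negative. The sum over all times is at most $-\chi n/2$. Hence at least $\chi n/(2\|\varphi\|_\infty)$ times are good.

By uniform continuity of $\varphi$, there is $\rho>0$ with the following property. If $j$ is good for $p$, the forward images of the centre arc of radius $\rho$ around $f^jp$ shrink exponentially. This arc then contains no other periodic point. So, on a given circle, each time $j$ is good for at most $C/\rho$ of the points under consideration. Summing over $j$ bounds their number by $2C\|\varphi\|_\infty/(\rho\chi)$.
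\end{proof}

\end{document}
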